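\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}\newcommand{\z}{\mathfrak z}\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}\newcommand{\fu}{\mathfrak u}
\newcommand{\so}{\mathfrak{so}}\newcommand{\su}{\mathfrak{su}}\newcommand{\syp}{\mathfrak{sp}}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathbb O}\newcommand{\F}{\mathbb F}\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\diag}{\mathrm{diag}}\newcommand{\Ad}{\mathrm{Ad}}\newcommand{\rk}{\mathrm{rk}\,}

\begin{document}
\title{Killing fields and the classification of positively curved homogeneous Finsler spaces}
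\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we classify the simply connected coset spaces which admit an invariant Finsler metric of positive flag curvature. No assumption is made on reversibility or on the S-curvature. Besides the spaces of the Riemannian classification, the list consists of the unit tangent bundles of the compact rank one symmetric spaces, one further infinite family, and three spaces of dimensions $9$, $11$ and $11$. Both the obstructions and the metrics come from a curvature formula in terms of Killing vector fields.
\end{abstract}

\section{Introduction}

The homogeneous Riemannian manifolds of positive curvature were classified by Berger, Wallach, Aloff--Wallach and B\'erard-Bergery; see \cite{WZ} for a complete proof. The corresponding problem in Finsler geometry \cite[Problem 1.1]{XDHH} asks for all coset spaces with an invariant metric of positive flag curvature.

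This problem was first solved for Randers and $(\alpha,\beta)$-metrics with vanishing S-curvature \cite{HD,XD2}. Xu, Deng, Huang and Hu \cite{XDHH} settled the even dimensional case, where no new space occurs. In odd dimensions, Xu--Deng \cite{XD3} and Xu--Ziller \cite{XZ} assumed reversibility, and reduced the problem to the Riemannian list and five undecided candidates. A further special class of metrics is treated in \cite{XX}.

The purpose of this article is to solve the problem in general. All metrics are smooth and strongly convex on the slit tangent bundle.

\begin{theorem}\label{main}
Let a compact connected Lie group $G$ act almost effectively on the simply connected space $G/H$. Then $G/H$ admits an invariant Finsler metric of positive flag curvature if and only if it admits an invariant Riemannian metric of positive curvature, or $(G,H)$ is locally isomorphic to one of the following pairs.
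\begin{enumerate}
\item[(a)] $T^1S^n=SO(n+1)/SO(n-1)$, $n\ge3$, $T^1S^6=G_2/SU(2)_{\rm long}$, and $T^1S^7=Spin(7)/SU(3)$.
\item[(b)] $T^1\C P^n=SU(n+1)/\{\diag(\zeta,\zeta,A)\}$, $n\geq3$.
\item[(c)] $T^1\HH P^n=Sp(n+1)/\{\diag(q,q,A):q\in Sp(1),A\in Sp(n-1)\}$, $n\ge2$.
\item[(d)] $T^1\OO P^2=F_4/Spin(7)$.
\item[(e)] $Sp(n+1)/\{\diag(\zeta,\zeta,A):\zeta\in U(1),A\in Sp(n-1)\}$, $n\ge1$.
\item[(f)] $Sp(2)/\{\diag(\zeta^3,\zeta)\}$, $G_2/SU(2)_{\rm short}$, and $SU(4)/\{\diag(\zeta A,\zeta,\bar\zeta^3):A\in SU(2)\}$.
\end{enumerate}
\end{theorem}

The subscripts indicate the root defining $SU(2)$. In particular, $S^2\times S^3$ and $S^6\times S^7$ carry positively curved homogeneous Finsler metrics. The space (d) is absent from the list for exceptional groups in \cite{XZ}. The induction there excludes Stiefel manifolds as fixed point sets, which requires reversibility.

We calculate curvature from Killing fields, as Xu and Deng \cite{XD1} did for the spray and the S-curvature. Another general curvature formula is due to Huang \cite{Hu}. Our use of fixed point sets follows \cite{WZ,XZ}. The metrics are perturbations of normal homogeneous ones, and the expansion we use extends the Riemannian one of Huizenga and Tapp \cite{HT}. In the Finsler case it contains a second derivative along geodesics, which allows positivity to be moved along them. One step uses rapid oscillations, in the spirit of convex integration \cite{Gr}.

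Section 2 collects known results. In Section 3 we derive the curvature formula, and in Section 4 we show that no other spaces occur. Sections 5 and 6 give a general existence theorem, which is applied to (a)--(f) in Section 7.

\section{Preliminaries}

We refer to \cite{BCS} for Finsler geometry. Along a geodesic $\gamma$, the covariant derivative $D$ is compatible with $g=g_{\dot\gamma}$, and Jacobi fields satisfy $D^2J+RJ=0$. Positive flag curvature means that $g(RJ,J)>0$ whenever $J$ is not parallel to $\dot\gamma$. For a positively curved $G/H$ of dimension at least two we use the following facts; see \cite{XDHH,XZ}.
\begin{enumerate}
\item The fundamental group is finite. The difference $\rk G-\rk H$ is $0$ in even dimensions and $1$ in odd dimensions.
\item For $L\subset H$, the orbit through $eH$ of the identity component of the centralizer of $L$ is totally geodesic. It is positively curved if its dimension is at least two.
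\item Finsler submersions preserve positive flag curvature.
\item If the dimension is even and the action is almost effective, then $G$ is simple and $(G,H)$ is locally in the Riemannian list. If moreover $H$ has a central circle, the space is locally $SU(n+1)/U(n)$, $Sp(n)/Sp(n-1)U(1)$ or $SU(3)/T^2$.
\end{enumerate}

Fix a bi-invariant inner product $\la\cdot,\cdot\ra$ and write $\g=\h+\m$ orthogonally. Subscripts denote projections. We write $\z(p)$ for the centralizer of $p$ in $\g$, and $\g^L$ for the vectors fixed by $L$.

An invariant metric $F$ corresponds to the function $\mathcal H=\frac12F^{*2}$ on $\m$, where $F^*$ is the dual norm. Extend $\mathcal H$ smoothly, $2$-homogeneously and $\Ad(H)$-invariantly to a neighborhood of $\m\setminus0$ in $\g$. Let $X$ and $A$ be its gradient and Hessian at $p\in\m\setminus 0$, and let $A_\m$ be the compression of $A$ to $\m$. Invariance gives
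\begin{equation}\label{inv}
[p,X]_\h=0,\qquad ([v,X]+[p,Av])_\h=0\quad(v\in\m).
\end{equation}
The geodesics are the curves $x(t)H$ with $x^{-1}\dot x=X$ and $\dot p=[p,X]$. After translation to the origin, the velocity is $X_\m=A_\m p$ and the fundamental tensor is $g=A_\m^{-1}$.

\section{Killing fields and the flag curvature}

Along a geodesic, the Killing field of an element of $\g$ is the Jacobi field $Z(t)_\m$, where $\dot Z=[Z,X]$. For two such fields, the Killing equation and the vanishing of the torsion give
$$g(DZ,W)-g(Z,DW)=-\la p,[Z,W]\ra.$$
Put $w=A_\m^{-1}Z_\m$. Adding the derivative of $g(Z,W)=\la w,W\ra$, we get
\begin{equation}\label{DZ}
2A_\m^{-1}DZ=\dot w-[w,X]-[p,Z].
\end{equation}

\begin{theorem}\label{formula}
For $v\in\m$ put $Z=Av$, $u=([Z,X]-\dot Av)_\m$ and $d=[v,X]+[p,Z]$. Then $\mathcal R(p,v)=g(RZ_\m,Z_\m)$ is given by
\begin{align*}
\mathcal R={}&-\tfrac34\la A_\m^{-1}u,u\ra-\tfrac12\la u,d\ra+\tfrac14\la Ad,d\ra\\
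&+\la[v,X],[Z,X]\ra-\la[v,Z],A\dot p\ra+\tfrac12\la\ddot Av,v\ra .
\end{align*}
\end{theorem}
\begin{proof}
Take the Killing field with $Z(0)=Av$. At $t=0$ we have $w=v$ and $\dot w=A_\m^{-1}u$, so $2DZ=u-A_\m d$. Differentiating twice gives
$$\tfrac12\tfrac{d^2}{dt^2}g(Z,Z)=\la A_\m^{-1}u,u\ra+\la v,[[Z,X],X]+[Z,A\dot p]\ra-\tfrac12\la\ddot Av,v\ra.$$
By the Jacobi equation, the left side is $g(DZ,DZ)-\mathcal R$.
\end{proof}

\begin{lemma}\label{obs}
Let $G/H$ be positively curved.
\begin{enumerate}
\item[(1)] Let $L\subset H$, and let $\n$ be a nontrivial isotypic component of $L$ in $\g$. If $[p,\n]=0$ for some nonzero $p\in\m^L$, then $\n\subset\h$.
\item[(2)] The space is not locally $SO(k+4)/SU(2)SO(k)$ with $k\ge3$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use the extension $\mathcal H(q_\m)$. Suppose that along a geodesic there is a nonzero subspace $W(t)\subset\m\cap\z(p)\cap p^\perp$ which is $A$-invariant and is transported by $\dot Z=[Z,X]$. By (\ref{DZ}), $W$ is parallel. It has a frame of Jacobi fields with vanishing Wronskians. Thus $Z\mapsto DZ$ is a symmetric solution of $DS+S^2+R=0$ on $W$, defined for all time. Taking the trace contradicts the positive lower bound of $R$. It remains to find $W$.

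(1) The curves $p(t)$ and $X(t)$ stay in $\g^L$, so $[p(t),\n]=0$. The space $\n\cap\h$ annihilates $p(t)$ and hence $X(t)$. We can therefore take $W=\n\cap\m$, unless it is zero.

(2) Take $L=SO(k-1)$ and $p(0)=e_1\wedge e_5$. Then $p(t)$ is a decomposable form in $\so(5)$ orthogonal to $\su(2)$, so $p=y\wedge e_5$ with $y\in\R^4$. By (\ref{inv}), the $\R^4\wedge e_5$ component of $X$ is a multiple of $p$. The identity $A[h,p]=[h,X]$ for $h\in e_5\wedge\R^{k-1}$ shows that $A$ preserves $y\wedge\R^{k-1}$. Let $W$ be its orthogonal complement in $\R^4\wedge\R^{k-1}$. This is $\z(p)\cap(\R^5\wedge\R^{k-1})$, so it is transported as required.
\end{proof}

\section{The possible coset spaces}

In this section we prove the ``only if'' part of Theorem \ref{main}. We may assume that $G/H$ is odd dimensional. Choose a Cartan subalgebra $\ft=\ft_H+\R z$ with $z\in\m$. Write $\g_\alpha$ for the root planes and $\bar\alpha=\alpha|_{\ft_H}$. Every subspace $U\subset\ft$ containing $z$ gives a subgroup $L\subset T_H$, the closure of $\exp U^\perp$, such that the roots of $\g^L$ are the roots in $U$.

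\begin{lemma}\label{ideals}
Let $L\subset T_H$.
\begin{enumerate}
\item[(1)] A simple ideal of $\g^L$ orthogonal to $z$ lies in $\h$. In particular, $\g_\gamma\subset\h$ if $\gamma\perp z$ and the roots in the span of $\gamma,z$ form a system $A_1$ or $2A_1$.
\item[(2)] If $\g$ is not simple, then $G/H$ is in the Riemannian list or is $T^1S^3$.
\item[(3)] If two simple ideals of $\g^L$ are not orthogonal to $z$, then $z$ is parallel to a sum $\alpha+\beta$ of long roots of these ideals. Unless both have rank one, $\bar\alpha$ is a root of $\h$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), apply Lemma \ref{obs}(1) in the fixed point set, with $p=z$ and the maximal torus of the ideal.

If $\g$ has a center, it is one dimensional and the semisimple part is transitive. The quotient by the central circle is one of the three spaces in Section 2. So we have a sphere or a $U(3)$-homogeneous space $SU(3)/S^1$. By (1), applied to $\diag(-1,-1,1)$, the circle is not $\diag(\zeta,\bar\zeta,1)$. These spaces are in the Riemannian list.

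Let $\g=\g_1+\g_2$ be semisimple, with $\g_1$ simple of rank at least two and $\g_2\neq0$. The nontrivial weight spaces of $\ft_H\cap\g_1$ generate $\g_1$, so they do not all lie in $\h$. Lemma \ref{obs}(1) gives $\g_2\cap\m=0$, that is, $\h$ projects onto $\g_2$. Then $\h\cap\g_2$ is an ideal of $\g$ and vanishes. Hence $\g_2=\su(2)$ and $\h=\h_1+\Delta\su(2)$. Dividing by a circle of the second factor, we find that $(\g_1,\h_1)$ is $(\syp(n),\syp(n-1))$ or $(\su(3),\R\,\diag(i,i,-2i))$. Again the space is in the Riemannian list.

Finally, let $\g$ be a sum of copies of $\su(2)$, with roots $\alpha_i$. By (1), none is orthogonal to $z$. If $\bar\alpha_i=\pm\bar\alpha_j$ for some $i\ne j$, there are just two factors, and we get $S^3$ or $T^1S^3$. Otherwise $\h=\ft_H$, and we may assume $\bar\alpha_2\notin\Z\bar\alpha_1$. This contradicts Lemma \ref{obs}(1) for $p\in\g_{\alpha_1}$ and its stabilizer.

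This proves (2). Applying the same list to the fixed point set of $L$ gives (3).
\end{proof}

\medskip
From now on $\g$ is simple of rank at least two. We describe $z$ up to scale and automorphisms, in the usual coordinates.

\medskip\noindent\textbf{Rank two.}
For $A_2$, if $z=(1,1,-2)$, Lemma \ref{ideals}(1) gives $S^5$. Otherwise we have a positively curved Aloff--Wallach space.

For $C_2$, let $\ft_H$ be spanned by $(k,l)$, with coprime $k\geq l\geq0$. If $l=0$, Lemma \ref{ideals}(1) gives $S^7$. For $(1,1)$ and $(3,1)$ we get the two circle quotients in (e) and (f), $T^1S^4$, and the Berger space. In all other cases $\h=\ft_H$ and $2l\not\equiv0,\pm k\pm l\pmod{2k}$. This contradicts Lemma \ref{obs}(1) with $p\in\g_{2e_1}$ and $\n=\g_{2e_2}$.

For $G_2$, the short roots restrict to $k,l,k+l$ and the long roots to $k-l,k+2l,2k+l$. Modulo $2k+l$ these are, up to sign, $k,2k,k,3k,3k,0$. If $2k+l>5$, then $\h=\ft_H$, and Lemma \ref{obs}(1) excludes it, using the orthogonal roots of weights $2k+l$ and $l$. In the remaining cases apply Lemma \ref{ideals} to the involution in $T_H$. It excludes $(2,1)$, and gives $SU(2)_{\rm long}$ for $(1,0)$ and $SU(2)_{\rm short}$ for $(1,1)$.

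\medskip\noindent\textbf{Rank three.}
The torus $T_H$ meets the torus of the standard $SU(3)$ in at least a circle. So we may assume that it contains $\iota=\diag(-1,-1,1)\in SU(3)$, and apply Lemma \ref{ideals} to $\iota$.

For $A_3$ we get $z=(0,0,x,y)$ modulo scalars. If $xy(x-y)\neq0$, then $\h=\su(2)+\R$. Indeed, the semisimple rank two subalgebras containing this block $\su(2)$ are $\su(3)$, $2\su(2)$ and $\syp(2)$, and they have $xy(x-y)=0$. Take $p\in\g_{e_1-e_3}$ and its stabilizer in $T_H$. Modulo $e_1-e_3$, the other roots are $\pm u,\pm w,\pm(u+w)$, with $u=e_2-e_1$ and $w=e_1-e_4$, and $z$ is parallel to $(x+y)u+(3y-x)w$. By Lemma \ref{obs}(1), the module $\g_{e_2-e_4}$ is trivial or equivalent to another root plane. Thus $z$ is parallel to $u$, $w$, $u+w$, $2u+w$ or $u+2w$, that is,
$$x/y\in\{3,\,-1,\,1,\,5/3,\,1/3\}.$$
The same holds for $y/x$. So $z$ is $e_1$ modulo scalars, a root, $(1,1,-1,-1)$ or $(1,1,-2,0)$. The last case is the third space in (f).

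For $B_3$, the ideals of $\g^\iota$ have roots $e_1\pm e_2$ and $e_3$. If $z=e_1\pm e_2$, then $\h=\su(2)+\so(3)$, contrary to Lemma \ref{obs}(2). So $z$ is $e_1$ or $(1,1,1)$.

For $C_3$, the rank two case leaves $z=e_1$, $e_1+e_2$ and $3e_1+e_2$. In the last case $T_H$ contains $\diag(\zeta,-1,\bar\zeta)$ with $\zeta=e^{i\pi/3}$. Its centralizer has roots $\pm2e_2,\pm(e_1+e_3)$, contrary to Lemma \ref{ideals}(3).

\medskip\noindent\textbf{Higher rank.}
Call two independent roots $\alpha,\beta$ a \emph{split pair} if their span contains only the roots $\pm\alpha,\pm\beta$, and neither is orthogonal to $z$. In the classical types, a split pair with disjoint indices exists unless $z=e_1$. In $E_n$ and $F_4$, one exists unless $z$ is a root. To see this, take a long root $\alpha\not\perp z$. The space $\alpha^\perp$ is spanned by roots, and in $F_4$ by short roots.

Given a split pair, consider the roots in the span of $\alpha,\beta,z$. Either Lemma \ref{ideals}(3) applies, or they form an irreducible system of rank three. Hence $z$ is $e_1$ in a classical type, a root, the sum of a split pair, or $(1,1,-2,0)$ in a Levi subsystem $A_3$.

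The following cases contradict Lemma \ref{ideals}(3), applied to the span of $\alpha,\beta,z$.
$$\begin{array}{c|c|c|c}
&z&\alpha,\ \beta&\text{roots in the span}\\\hline
A_4&(1,1,-2,0,0)&e_1-e_4,\ e_2-e_5&2A_1\\
A_5&(1,1,-1,-1,0,0)&e_1-e_5,\ e_2-e_6&2A_1\\
B_4&(1,1,1,0)&e_1+e_4,\ e_2+e_3&B_2+A_1\\
B_5&(1,1,1,1,0)&e_1+e_5,\ e_2&2A_1\\
C_4&(1,1,1,1)&2e_1,\ e_2+e_3&C_2+A_1\\
D_4&(1,1,2,0)&e_1+e_4,\ e_1-e_4&2A_1\\
D_5&(1,1,1,1,0)&e_1+e_5,\ e_1-e_5&2A_1
\end{array}$$
If $z$ is a root of $D_4$, then $\h=\su(2)+\so(4)$, contrary to Lemma \ref{obs}(2).

These cases, and those excluded in rank three, cannot occur in a Levi subsystem whose span contains $z$. In $E_n$ each of the three kinds of $z$ is conjugate into $D_5$ and is thereby excluded. In $F_4$, a long root is excluded by $B_3$, and the sum of a split pair is $(2,1,1)$ in $C_3$.

The surviving cases of rank at least three, apart from the one in (f), are listed below. Lemma \ref{ideals}(1) gives the subalgebra $\h_0\subset\h$. Its proper extensions of the same rank are read off from the representation of $\h_0$ on $\g$.
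$$\begin{array}{c|c|c|c}
&z&\h_0&\text{extension}\\\hline
A_n&e_1&\su(n)&\\
A_n&e_1-e_2&\su(n-1)+\R&\\
A_4&(1,1,-1,-1,0)&2\su(2)+\R&\syp(2)+\R\\
B_n&e_1&\so(2n-2)&\so(2n-1)\\
B_3&(1,1,1)&\su(3)&\g_2\\
B_4&(1,1,1,1)&\su(4)&\mathfrak{spin}(7)\\
C_n&e_1&\syp(n-1)&\\
C_n&e_1+e_2&\syp(n-2)+\R&\syp(n-2)+\Delta\syp(1)\\
D_n\ (n\geq3)&e_1&\so(2n-2)&\so(2n-1)\\
F_4&e_1&\so(6)&\so(7)
\end{array}$$
In the rows $A_4$ and $B_4$ we have $\h\ne\h_0$, by Lemma \ref{ideals}(3) for a subsystem $A_2+A_1$, respectively $B_2+A_1$. The same holds in the row $B_n$, since otherwise $SO(2n-3)$ would have the group $SO(4)$ as fixed point set, contrary to the rank condition. Through $B_3$ it also holds for $F_4$. Every remaining pair is a sphere, the Berger space $SU(5)/Sp(2)S^1$, or one of (a)--(e). This proves the ``only if'' part.

\section{Perturbations of a normal homogeneous metric}

Let $\phi$ be a smooth $\Ad(H)$-invariant function on the unit sphere of $\g$, extended $2$-homogeneously. Denote its gradient and Hessian at $p$ by $a$ and $\Psi$. A prime will denote the derivative along the flow
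\begin{equation}\label{flow}
p'=n:=[p,a],\qquad v'=[v,a].
\end{equation}
This flow preserves the condition $p\in\m$, the isotropy group $H_p$ and the adjoint orbit of $(p,v)$. It need not preserve the condition $v\in\m$. Put
$$b=\Psi v,\qquad\beta=[b,p],\qquad s=[v,a]_\h=(v_\h)',$$
\begin{equation}\label{T}
T=\tfrac12\la b,v\ra''+\la\Psi\beta,\beta\ra+\la\beta,b'-[b,a]\ra .
\end{equation}
By a \emph{pair} we mean orthonormal commuting vectors $p,v\in\m$. A pair is \emph{good} if $s\ne0$ or $T>0$, and \emph{bad} otherwise. The bad pairs form a compact set. A compact set of good pairs remains good under $C^4$-small changes of $\phi$.

\begin{theorem}\label{crit}
If all pairs are good, then $\mathcal H=\frac12|p|^2+\epsilon\phi$ defines a metric of positive flag curvature for all small $\epsilon>0$.
\end{theorem}
\begin{proof}
It suffices to show that $\mathcal R(p,v)>0$ for all orthonormal $p,v\in\m$. Put $c=[v,p]$, $\alpha=[v,a]$ and $\gamma=[b,a]$. By (\ref{inv}), $\alpha_\h=\beta_\h=s$. In Theorem \ref{formula} we have
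$$u=(c+\epsilon(\alpha+\beta)+\epsilon^2(\gamma-\Psi'v))_\m,\quad d=\epsilon(\alpha-\beta),\quad\dot p=\epsilon n,\quad\ddot A=\epsilon^3\Psi''.$$
The Jacobi identity gives $\la[v,b],n\ra=\la c,\gamma\ra-\la\alpha,\beta\ra$. Substitution yields
$$\mathcal R=\tfrac14|c|^2+\tfrac34|c_\h+2\epsilon s|^2+\epsilon^3T_0+O(\epsilon|c|^2+\epsilon^2|c|+\epsilon^3|s|+\epsilon^4),$$
where
\begin{align*}
T_0={}&\Psi(\alpha,\alpha)+\Psi(\alpha,\beta)+\Psi(\beta,\beta)-\la\alpha+\beta,\gamma\ra\\
&+\Psi'(v,2\alpha+\beta)-\Psi([v,b],n)+\tfrac12\Psi''(v,v).
\end{align*}
Since $v'=\alpha$ and $v''=[\alpha,a]+[v,\Psi n]$, expanding (\ref{T}) shows that $T_0=T$. Absorbing the error terms, we get
$$\mathcal R\ge C_1\epsilon^2(|c|^2+|s|^2)+\epsilon^3T-C_2\epsilon^4$$
with $C_1>0$. As $T>0$ on the compact set $c=s=0$, the assertion follows.
\end{proof}

\medskip
We need two ways of increasing $T$.

\begin{lemma}\label{square}
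Let $k$ be a vector valued function. Suppose that $k=k'=dk(v)=0$ at a pair, and that $k''=0$ or $d^2k(v,v)=0$ there. Adding $\frac12\Lambda|k|^2$ to $\phi$, with $\Lambda>0$, leaves $a$ and $\beta$ unchanged there, and increases $T$ by at least $\frac34\Lambda|dk(\beta)|^2$.
\end{lemma}
\begin{proof}
The trajectory changes by $O(t^3)$. With $\mu=dk(\beta)$ and $\nu=(dk(v))'$, the three terms of (\ref{T}) increase by $\Lambda|\nu|^2$, $\Lambda|\mu|^2$ and $\Lambda\la\mu,\nu\ra$.
\end{proof}

\begin{lemma}\label{average}
Suppose that along a trajectory $\Psi$ has a summand $Q$ which vanishes on $\z(p)^\perp$. Then $Q$ does not contribute to $\beta$, and contributes $\frac12Q(v,v)''$ to $T$. If
\begin{equation}\label{Q}
Q(v,v)=\int_{-1}^1(1-|t|)^2U(p(t),v(t))\,dt,
\end{equation}
with $U$ quadratic in $v$, this contribution is $\int_{-1}^1U(p(t),v(t))\,dt-2U(p,v)$.
\end{lemma}
\begin{proof}
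The vectors $Qv$ and $(Qv)'-[Qv,a]$ lie in $\z(p)$, which is orthogonal to $\beta$. The last assertion follows by integrating twice by parts.
\end{proof}

\medskip
Fix an isotropy group $L$, and put $\Sigma_L=\{p\in\m:|p|=1,\ H_p=L\}$. This is an open subset of the sphere of $\m^L$, on which $N=N_H(L)/L$ acts freely. Let $\g_L$ be the orthogonal complement in $\g^L$ of the central ideal $\g^L\cap{\rm Lie}(L)$. Let $\h_L=\h\cap\g_L$, which is the Lie algebra of $N$. We call $(\g_L,\h_L)$ the \emph{core}. Write $G_L$ for the connected group of $\g_L$, and $\z_L(p)=\z(p)\cap\g_L$.

By the slice theorem, the $\g_L$-component of $a$ at $p\in\Sigma_L$ can be any vector orthogonal to $[\h_L,p]$. Hence $n$ can be any tangent vector of the \emph{leaf} $\Ad(G_L)p\cap\Sigma_L$. The leaf is a manifold of dimension $\dim\g_L-\dim\z_L(p)-\dim\h_L$.

We call $p$ an \emph{equilibrium} if $n\in[\h_L,p]$. Then $a\in\xi+\h$ for a unique $\xi\in\z_L(p)$, and $v(t)\in\Ad(H)e^{-t\,{\rm ad}\,\xi}v$.

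Invariant polynomials are dense among invariant functions on the sphere. By \cite{Sc}, those of a sufficiently large bounded degree realize, at every point, all invariant jets of a given order. By a \emph{generic} $\phi$ we mean such a polynomial outside a semialgebraic set of positive codimension. We use the standard dimension theory of semialgebraic sets \cite{BCR}.

\begin{lemma}\label{generic}
\begin{enumerate}
\item[(1)] Let $\mathcal E$ be an $N$-invariant semialgebraic set of elements $(p,\xi)$ with $p\in\Sigma_L$ and $\xi\in\z_L(p)$. If $\dim\mathcal E<\dim\g_L-\dim\h_L$, then a generic $\phi$ has no equilibrium with $(p,\xi)\in\mathcal E$.
\item[(2)] Let $Z\subset\Sigma_L\times\g$ be semialgebraic. Suppose it contains no nonempty submanifold tangent to the fields (\ref{flow}) of all invariant functions. Then for generic $\phi$, an arc of a trajectory can lie in $Z$ only if $p$ is an equilibrium.
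\end{enumerate}
\end{lemma}
\begin{proof}
(1) The set of triples $(\phi,p,\xi)$ in question has dimension $\dim\mathcal E+2\dim\h_L-\dim\g_L$ more than the space of polynomials. Its nonempty fibers over that space have dimension at least $\dim\h_L$.

(2) By induction on the dimension, $Z$ is a finite union of semialgebraic manifolds, at each point of which some field is not tangent. Fix a point of one of them, and a $\phi$ for which $p$ is not an equilibrium. There is an invariant polynomial $\chi$ of bounded degree with $\chi(p)=0$ and $\chi'(p)\ne0$, whose field $\Xi$ is not tangent. Varying $\phi$ in the direction $\chi^j$, $j\geq2$, displaces the trajectory by $\chi'(p)^{j-1}t^j\Xi+O(t^{j+1})$. Thus contact of order $J$ with the manifold imposes at least $J-1$ independent conditions on $\phi$. Take $J-1>\dim Z$.
\end{proof}

\section{An existence theorem}

A \emph{flat} of the core is a two dimensional abelian subspace of $\m^L$ which meets $\Sigma_L$. Let $\mathcal C$ be the set of Cartan subalgebras of $\g_L$ containing a flat. Put
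$$d_L=\dim\g_L-\rk\g_L-\dim\h_L,\qquad V_p=\z_L(p)\cap\m\cap p^\perp .$$
We say that $L$ satisfies condition (A) if there are no flats, or one of the following holds.
\begin{enumerate}
\item[(A1)] The core has rank two, and the special flats form a set of dimension at most $d_L-2$. Here a flat is \emph{special} if it has a basis $p,v$ with $p\in\Sigma_L$ and $[\h_L,v]\subset[\h_L,p]$.
\item[(A2)] The core has rank three or four, $\m^L$ has no three dimensional abelian subspace, and $\dim\mathcal C\le d_L-2$. In rank four, the points with $\dim V_p\ge2$ are nowhere dense among the $p\in\Sigma_L$ for which $\z_L(p)$ has a two dimensional center.
\end{enumerate}

For a nontrivial isotypic component $\n$ of $L$ in $\g$, put
$$K_p=\z(p)\cap\n,\qquad E_p=([p,\n]\cap\m)\ominus[p,\h\cap\n],\qquad Y=\{p\in\Sigma_L:K_p\cap\m\ne0\}.$$
Thus $\dim E_p=\dim[p,\n]-2\dim[p,\h\cap\n]$. The weights of $\g_L$ on $\g$ divide a Cartan subalgebra into cells. Their saturations under $G_L$ and $N$ divide $\Sigma_L$ into manifolds which are unions of leaves, and which we also call \emph{cells}. We say that $L$ satisfies condition (B) if, for each $\n$ and each cell $S$ meeting $Y$, one of the following holds.
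\begin{enumerate}
\item[(B1)] $Y\cap S$ has smaller dimension than the leaves in $S$.
\item[(B2)] $S$ is a finite union of leaves, and $K_p$ embeds in $E_p$ as an $L$-module.
\item[(B3)] $Y\cap S$ is one $N$-orbit, and $s$ is injective on $K_p\cap\m$ for some $\phi$.
\end{enumerate}

\begin{theorem}\label{exist}
If every isotropy group of $H$ on $\m\setminus0$ satisfies (A) and (B), then $G/H$ admits an invariant Finsler metric of positive flag curvature.
\end{theorem}
\begin{proof}
We make all pairs good in finitely many stages, treating larger isotropy groups first. The pairs already treated always form a compact set. So we may pass to a nearby generic $\phi$ whenever necessary, and the bad pairs of the current stage lie over a compact subset of the current stratum.

Fix $L$. At $p\in\Sigma_L$, the map $s$ is linear and equivariant in $v$, and $T$ is an invariant quadratic form. It therefore suffices to consider vectors $v$ in a single isotypic component.

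In Steps 1 and 2 we take $v\in V_p$. Then $s$ and $T$ depend only on $\phi|_{\g_L}$. An $N$-invariant change supported near a compact subset of $\Sigma_L$ extends $H$-invariantly, with support away from the larger isotropy types. We work on a level set $S$ of $\dim\z_L(p)$, starting with the largest value.

\medskip\noindent\emph{Step 1: $v$ is central in $\z_L(p)$.}
Then $V_p=\R v$, since there is no three dimensional abelian subspace. The flat is recovered smoothly from $p$ as the intersection of $\m$ with the center of $\z_L(p)$. Stratify these flats into $N$-invariant semialgebraic manifolds, separating the special ones in case (A1). Treat the strata in order of increasing dimension. The points of $S$ on the flats of one stratum form a manifold $M_0$, which near $p$ contains the great circle with direction $v$. There are two possibilities.

(i) $M_0$ has smaller dimension than a leaf. This holds in case (A2) and for special flats, because each flat lies in a family of Cartan subalgebras of dimension $\dim\z_L(p)-\rk\g_L$. Since $v$ is tangent to $M_0$ and normal to the leaf, the possible values of $n$ span at least two dimensions modulo $TM_0$. By Lemma \ref{generic}(1), there are generically no equilibria in $M_0$.

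(ii) Otherwise the rank is two and the flats are not special. Extend $v$ locally to the unit field in $\z_L(p)\cap p^\perp$. The function $v_\h$ vanishes on $M_0$ and has derivative $s$ along $n$, which is nonzero for some $\phi$. Thus $M_0$ is a hypersurface of $\Sigma_L$, transverse to the leaves, and $s=0$ implies $n\in TM_0$. Generically no equilibrium in $M_0$ has $\beta\in TM_0$. Indeed, the count of Lemma \ref{generic}(1) is an equality here, and $\beta\in TM_0$ is one further condition. To see this, take an $\Ad(G_L)$-invariant $\theta$ with $d\theta(v)\ne0$, and $\chi$ with $\chi(p)=0$. Adding $(\theta-\theta(p))\chi$ fixes $a(p)$ and changes $\beta$ by $-d\theta(v)n_\chi$, where $n_\chi=[p,\nabla\chi]$.

We proceed in two rounds. In the first we treat the points with $n\in TM_0$, and put $W=TM_0$. In the second, needed only in case (i), we treat the points with $n\notin TM_0$, and put $W=TM_0+\R n$. In either round let $B$ be the compact set of bad points under consideration for which $\beta\in W$.

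It suffices to make $B$ empty. Indeed, let $k$ be a cutoff times the $W^\perp$-component of the normal coordinate of $M_0$. Adding $\frac12\Lambda|k|^2$ changes neither $s$ nor $n$ on $M_0$. By Lemma \ref{square} and compactness, a large $\Lambda$ finishes the round.

For generic $\phi$, the points of $M_0$ near $B$ are not equilibria. By Lemma \ref{generic}(2), their trajectories leave $M_0$ at arbitrarily small times of both signs. At such a point choose a small flow box in $\Sigma_L/N$, with coordinates $(t,y)$, whose two ends miss $M_0$. It supports a cutoff $\rho\geq0$, equal to $1$ near the point, with $\rho'=0$ near $M_0$. Then $\omega=t^2\rho$ has $\omega''\ge0$ on $M_0$, with strict inequality at the point. If $\chi$ is $\rho$ times a linear function of $(t,y)$, then $\chi''=0$ on $M_0$, and we can arrange that $n_\chi\notin W$ at the point.

Cover a neighborhood of $B$ in $M_0$ by finitely many compact invariant patches. Choose them so that near each patch there is an $N$-invariant function $\theta$, locally the restriction of an $\Ad(G_L)$-invariant function of degree zero, with $d\theta(v)\ne0$. We shall remove $B$ from one patch, keeping the new $B$ in an arbitrarily small neighborhood of the old one. Repeating this for each patch makes $B$ empty.

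Choose finitely many $\chi_j$ as above, such that at each point of $B$ in the patch some $n_{\chi_j}\notin W$. For functions $\omega_l$ as above and $2\pi$-periodic functions $f_l$, to be chosen, put
$$\phi_\delta=\phi+\kappa\delta\sum_j\sin(j\theta/\delta)\chi_j+\Lambda\delta^2\sum_lf_l(\theta/\delta)\omega_l .$$
With $\tau=\theta/\delta$, we claim that on $M_0$, up to errors $O(\delta)$, the quantities $s$ and $n$ are unchanged, while $\beta$ and $T$ become
\begin{equation}\label{limit}
\beta_\kappa=\beta-\kappa\,d\theta(v)\sum_jj\cos(j\tau)n_{\chi_j},\qquad
T_\kappa+\tfrac12\Lambda\,d\theta(v)^2\sum_l\ddot f_l(\tau)\omega_l''.
\end{equation}
Here $T_\kappa(p,\tau)$ is continuous, independent of $\Lambda$, $f_l$ and $\omega_l$, and equal to $T+O(\kappa)$.

In fact, $\nabla\theta$ commutes with $p$ and $v$. So the first sum changes the flow by $O(\kappa\delta)$, and the second by $O(\delta^2)$. Both $\tau$ and $d\theta(v)$ are constant along the new flow. The new Hessian is
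$$\Big(-\frac\kappa\delta\sum_jj^2\sin(j\tau)\chi_j+\Lambda\sum_l\ddot f_l(\tau)\omega_l\Big)d\theta\otimes d\theta+\Psi_1.$$
Here $\Psi_1$ is smooth in $(p,\tau,\delta)$, and at $\delta=0$ it is $\Psi+O(\kappa)$ and does not involve the second sum. Lemma \ref{average} applies to the first summand. The term of order $1/\delta$ disappears because $\chi_j''=0$ on $M_0$. This proves the claim.

Let $B_\kappa$ be the set of $(p,\tau)$ defined like $B$, using $\beta_\kappa$ and $T_\kappa$. Fix $\kappa>0$ so small that it lies over a small neighborhood of $B$. For each $p$ in the patch lying under $B_\kappa$, the function $\beta_\kappa(p,\cdot)$ is nonconstant modulo $W$. So $\beta_\kappa\notin W$ on a product $O\times I$, where $O$ is a neighborhood of $p$ and $I$ is an interval. Choose $\omega$ supported in $O$ with $\omega''(p)>0$, and a periodic $f$ with $\ddot f=1$ outside $I$.

Wherever $\beta_\kappa\in W$, we then have $\ddot f\omega''=\omega''\ge0$. Finitely many such terms make the last sum in (\ref{limit}) positive on the part of $B_\kappa$ over the patch. Take $\Lambda$ large and then $\delta$ small. By compactness, $\phi_\delta$ has the required property.

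\medskip\noindent\emph{Step 2: the other pairs over $S$ with $v\in V_p$.}
Now $p$ is singular in $\g_L$. We claim that, for generic $\phi$, no such pair has $v(t)\in\m$ for all small $t$.

We have $\dim\mathcal C<d_L$. A manifold of pairs tangent to all the flows would contain an open subset of $\{\Ad(x)(p,v):x\in G_L,\ \Ad(x)p\in\m\}$, giving $\dim\mathcal C\ge d_L$. By Lemma \ref{generic}(2), we need only consider equilibria at which $V_p$ contains a nonzero ${\rm ad}\,\xi$-invariant subspace. There are three cases, each excluded by Lemma \ref{generic}(1).

First, $\xi$ may commute with a nonzero vector of $V_p$. Then $p,\xi\in\ft$ for some $\ft\in\mathcal C$. The choices of $(p,\ft)$ have dimension at most $d_L-1$; in rank two this is because $p$ is singular. So those of $(p,\xi)$ have dimension less than $\dim\g_L-\dim\h_L$.

Second, $V_p$ may contain a root plane $\g_\alpha$ of a Cartan subalgebra $\ft\ni p,\xi$. Each unit $v\in\g_\alpha$ gives $\ker\alpha+\R v\in\mathcal C$, from which $\ft$ is recovered up to one parameter. The same bound follows.

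Third, two different root planes of $\z_L(p)$ may have the same frequency under $\xi$, with $\dim V_p\ge2$. If the center of $\z_L(p)$ has dimension $r+1$, all $(p,\xi)$ form a set of dimension $\dim\g_L-\dim\h_L+r$. Here $r=0$, or $r=1$ in rank four. The coincidence has codimension one, and for $r=1$ condition (A2) gives one more. This proves the claim.

Let $\mathfrak c_p$ be the complement of $p$ in the center of $\z_L(p)$. The remaining bad pairs lie over a compact subset of $S$ on which the projection $\mathfrak c_p\to\h$ is injective. Take a cutoff $\rho\ge0$, equal to $1$ there and supported where injectivity holds. Put $J(v)=(v_\h,[v,a]_\h)$ and
$$U(p,v)=\rho(p)\,{\rm dist}(J(v),J(\mathfrak c_p))^2 .$$
This is a quadratic form on the semisimple part of $\z_L(p)$, which is the normal space to the stratum of adjoint orbits through $p$. So there is an invariant function vanishing to second order on that stratum, with Hessian (\ref{Q}) along $S$.

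Adding $\Lambda$ times this function leaves $s$ unchanged over $S$. At pairs with $s=0$ it increases $T$ by $\Lambda\int_{-1}^1U\,dt\ge0$. Suppose that the integral vanishes at a bad pair. Then $J(v(t)+c(t))=0$ near $t=0$, for a smooth $c(t)\in\mathfrak c_{p(t)}$ with $c(0)=0$. Differentiating the first component gives $(c'-[c,a])_\h=0$. By injectivity $c'=[c,a]$, so $c=0$, contrary to the claim. Thus a large $\Lambda$ makes all these pairs good.

\medskip\noindent\emph{Step 3: $v\perp\g^L$.}
Having completed Steps 1 and 2 on $\Sigma_L$, treat the cells $S$ in order of increasing dimension in the Cartan subalgebra. We add functions vanishing to second order along $\Ad(H)\g^L$. This affects neither the flow over $\Sigma_L$ nor the pairs in $\m^L$. Their Hessians can be arbitrary invariant forms on the normal spaces $\n\ominus[\h\cap\n,p]$.

Let $\bar\beta$ be the component of $\beta$ in $E_p$. We claim that generically $v_\h$ and $\bar\beta$ do not both vanish along an arc of the trajectory of a bad pair. In case (B1) this follows from Lemma \ref{generic}, applied to $Y\cap S$. In case (B3) there are generically no bad pairs.

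In case (B2), the map $\bar\beta:K_p\to E_p$ can be varied arbitrarily without changing the flow. Its failure to be injective is a proper algebraic condition, so it is generically injective at all equilibria. Away from equilibria, multiply such a variation by the functions $\chi^j$ in the proof of Lemma \ref{generic}(2). This shows that the vanishing of $\bar\beta$ along an arc imposes arbitrarily many conditions. The claim follows.

Now apply Lemma \ref{average} with $U=\Lambda\rho(|v_\h|^2+|\bar\beta|^2)$ on $K_p$, where $\rho$ is a cutoff equal to $1$ under the bad pairs. For large $\Lambda$, all pairs over $S$ with $\bar\beta=0$ become good. Then apply Lemma \ref{square}, with $k$ a cutoff times the $E_p$-component of the normal coordinate. It vanishes along the trajectories, and a large coefficient makes the remaining pairs good.

This completes the induction, and Theorem \ref{crit} gives the metric.
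\end{proof}

\section{The spaces in the list}

In this last section we verify (A) and (B) for (c)--(f). This suffices. The fixed point sets of the scalar subgroups $U(1)$ and $Sp(1)$ in (c) give (b) and, up to covering, $SO(n+1)/SO(n-1)$. The other two pairs in (a) come from transitive subgroups.

\subsection{Cores of rank two}

The following cores will occur:
$$(\so(4),\so(2)),\quad(\su(3),\R\,\diag(i,i,-2i)),\quad(\so(5),\so(2)),\quad(\so(5),\so(3)),$$
and the first two pairs of (f). We show that a special flat contains a nonzero vector commuting with $\h_L$. Write $[h,v]=[\sigma h,p]$, with $\sigma$ a linear endomorphism of $\h_L$.

For a circle the assertion is clear. For $G_2$, subtracting a multiple of $p$ from $v$ makes $\sigma$ singular. Since $\m=\su(2)+S^3\C^2$ and the second summand has no zero weight, $v\in\su(2)$. For $(\so(5),\so(3))$ we have $\m^L=\R+\R^3+\R^3$, and the components $p_1,p_2$ are independent. The equation gives $v_i=\lambda_ip_i$, with $\sigma-\lambda_i$ of rank at most one. So $\lambda_1=\lambda_2$.

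A nonzero vector commuting with $\h_L$ lies in a flat only for $(\so(5),\so(2))$. There these flats are spanned by $x\in\so(3)$ and a vector of $\R^2\otimes\ker x$. They form a three dimensional set, while $d_L=7$. So (A1) holds in all cases.

\subsection{Cores of rank three and four}

For $\F=\C$ or $\HH$, write elements of $\fu(k+2,\F)\ominus\fu(k,\F)$ as
$$(P,M)=\begin{pmatrix}P&M\\-M^*&0\end{pmatrix},\qquad P\in\fu(2,\F).$$
The elements $(P,M)$ and $(\tilde P,\tilde M)$ commute exactly when
\begin{equation}\label{comm}
[P,\tilde P]=M\tilde M^*-\tilde MM^*,\qquad P\tilde M=\tilde PM,\qquad M^*\tilde M=\tilde M^*M.
\end{equation}
If $M$ has rank two, this means that
\begin{equation}\label{herm}
(\tilde P,\tilde M)=(P\Theta,\Theta M),\quad\Theta\text{ Hermitian and commuting with }P\text{ and }MM^*.
\end{equation}

We consider six cores. In each, $\m^L$ is given by a condition $P\perp\mathfrak d$.

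Two have $\F=\C$ and $k=2$: the pair (b) for $n=3$, with $\mathfrak d=\R iI$, and the third pair in (f), with $\mathfrak d=\R\,\diag(i,-3i)$. In the latter we first subtract a scalar from each element of $\m$, which does not affect commutators.

The other four are (c) and (e) with $k=n-1\in\{1,2\}$. Identify $\syp(2)$ with $\so(5)$ through its action on the space $\R^5$ of traceless Hermitian matrices. Then $\mathfrak d=\so(3)$ in (c), and $\mathfrak d=\so(2)$ in (e).

A Cartan subalgebra of $\fu(k+2,\F)$ is spanned by the $u_jiu_j^*$, for an orthonormal basis $u_j$. The projections $w_j$ of the $u_j$ to $\F^k$ satisfy $\sum w_jw_j^*=I$. So the $w_jiw_j^*$ span at least $k$ dimensions, and $\m^L$ has no three dimensional abelian subspace.

If they span exactly $k$ dimensions, comparison of ranks shows that, after normalizing the $u_j$, each $w_j$ is a nonnegative multiple of a member of one orthonormal basis. Up to $U(2,\F)\times U(k,\F)$, there are thus two families, each with two parameters given by the lengths $|w_j|$. In the first, three of the $w_j$ are parallel. In the second, $k=2$ and they are parallel in pairs. The stabilizers contain a $k$-torus. So these Cartan subalgebras form sets of dimension at most $8$, $14$ and $20$, for $(\F,k)=(\C,2)$, $(\HH,1)$ and $(\HH,2)$.

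Let $\fa_1$ be the space of $P$-components of the corresponding abelian plane. The inequality $\dim\mathcal C\le d_L-2$ requires the condition $\fa_1\perp\mathfrak d$ to have at least the following codimension.
$$\begin{array}{c|c|c|c|c}
\F=\C&\text{(e)},\ k=1&\text{(e)},\ k=2&\text{(c)},\ k=1&\text{(c)},\ k=2\\\hline
2&2&1&4&3
\end{array}$$
In the first family $\fa_1\neq0$, and $\dim\fa_1=1$ requires two equal lengths. In the second, $\fa_1$ is spanned by $\diag(t_1i,0)$ and $\diag(0,t_2i)$, and each $t_j$ vanishes for one value of its parameter. Thus $\dim\fa_1=j$ occurs in codimension at least $2-j$.

In the complex cases and in (e), orthogonality to a $j$-dimensional space has codimension at least $j$ in the adjoint orbit of a generator of $\mathfrak d$. For $\diag(i,-3i)$ the orbit is a round sphere spanning $\fu(2)$. For (e) the orbit has dimension $6$ and meets the centralizer of a nonzero element in dimension at most $2$. So the critical set of its projection to $\fa_1$ has dimension at most $3$. In (b), only the second family meets $\Sigma_L$, and the condition forces $\fa_1=0$. The total codimension is therefore at least two.

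In (c) the condition says that a $3$-plane of $\R^5$ is isotropic for the $2$-forms in $\fa_1$. This has codimension $2$ for a form of rank two. For a form of rank four, the isotropic $3$-planes are the sums of its kernel and a Lagrangian plane. They form a connected manifold of codimension $3$, and a second independent form raises the codimension to at least $4$.

For $k=2$, the flats meeting $\Sigma_L$ belong to the second family and have $\fa_1\ne0$; see the isotropy groups below. So $\fa_1$ contains a form of rank four. For $k=1$, $\fa_1$ consists of matrices $iS$ with $S$ real symmetric, and these have rank four unless $S$ is traceless or scalar. By (\ref{comm}), $\fa_1\neq\R iI$. It consists of traceless matrices only when the three lengths are equal. This gives the required codimensions.

Finally, suppose the rank is four and $\dim V_p\ge2$. By (\ref{herm}), $MM^*$ is scalar and $P$ is a decomposable $2$-form. In (c), such a point has larger isotropy. In (e), we have $P\neq0$ and $\z_L(p)=\fu(2)+\fu(2)$. Modulo $N$, these points form a set of dimension $5$ in a stratum of dimension $7$. Hence (A2) holds for all six cores.

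\subsection{The families (c) and (e)}

Let $p=(P,M)$ with $M$ of rank $k\le2$. Its isotropy group is $Sp(n-1-k)\times L_1$, where $L_1$ is the stabilizer of $P$ and $MM^*$ in $Sp(1)$, respectively $U(1)$. Thus $L_1$ is $\{\pm1\}$, $U(1)$ or $Sp(1)$. After conjugation it acts by scalars, and $p\in\fu(k+2,\F)$ with $\F=\HH$, $\C$ or $\R$ respectively. The case $\F=\R$ occurs only in (c).

The cores have rank one or were treated above, so (A) holds. For (B) there are two components to consider. Dimensions of subsets of $\Sigma_L$ are counted modulo $N$.

\medskip\noindent\emph{The component ${\rm Hom}(\HH^{n-1-k},\HH^{k+2})$.}
Here $p\in Y$ exactly when $Pu=M^*u=0$ for some $u\ne0$. So $k\le1$.

If $k=0$, then $\F=\HH$ and $P$ has rank one. Thus $K_p\cong E_p$ and (B2) holds.

If $k=1$, we have (B1). For $\F=\R$ and $\C$ the condition is $P=0$; the dimensions are $1$ and $2$, and the leaves have dimensions $2$ and $4$. For $\F=\HH$ in (e), $Y$ has dimension $5$ and its leaves have dimension at least $6$. In (c) we have $P\neq0$, and the rank one matrices $P\perp\so(3)$ form one orbit up to scale. So $Y$ has dimension $1$, while the leaves have dimension $4$.

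\medskip\noindent\emph{The component $\syp(k+2)\ominus\fu(k+2,\F)$.}
This is $S^2\C^{k+2}$ or $S^2\R^{k+2}\otimes{\rm Im}\,\HH$.

Let $k=0$. For $\F=\R$, $Y$ is empty. For $\F=\C$ the leaf is open in a $2$-sphere. In (e) we have $K_p=\C$ and $E_p=\C^2$, giving (B2). In (c), $Y$ is an equator, giving (B1).

Let $k=1$ and $\F=\R$, and let $u$ be the unit axis of $p\in\so(3)$. The symmetric matrices commuting with $p$ are spanned by $I$ and $uu^T$. So $Y$ is given by $u_3^2=1/3$, and (B1) holds.

Let $k=1$ and $\F=\C$. Then $K_p\neq0$ only on the leaf with eigenvalues proportional to $(i,-i,0)$. There $K_p=\C^2$ is spanned by the symmetric products $u_+u_-$ and $u_0^2$ of the eigenvectors. In (e), $E_p=\C^2$ and (B2) holds.

In (c), note that the last coordinates of $u_+$ and $u_-$ have equal modulus. So the elements of $K_p$ with zero corner form one complex line. Its generator has $\tilde P\ne0$ by (\ref{comm}), since $\HH P^2$ has rank one. It lies in $\m$ only if ${\rm tr}\,\tilde P=0$. This is a proper analytic condition on every orbit of the upper block $SU(2)$, so (B1) holds.

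Let $k=2$. In (\ref{herm}) we have $\Theta\in\R^5$ orthogonal to the $L_1$-fixed vectors, so $MM^*$ is scalar. If $P\ne0$, then $\F=\C$, since for $\F=\R$ we would have $0\neq P\Theta\in\mathfrak d$. These points form a set of dimension at most $3$. They are regular in $\su(4)$, so their leaves have dimension $4$ and (B1) holds.

The points with $P=0$ form one orbit. There choose $a=(0,\Theta_0M)$, with $\Theta_0\neq0$ real, symmetric and traceless. The $\syp(n-1)$-component of $s$ is $\pm M^*[\Theta,\Theta_0]M\ne0$, so (B3) holds.

\subsection{The space (d)}

Write $\mathfrak f_4=\so(9)+\OO^2$, where $H=Spin(7)$ fixes a plane $\Pi\subset\R^9$ pointwise. Then $\m=\R+2\R^7+2\OO$. A vector with nonzero $\OO^2$-component has isotropy group inside $G_2$, hence equal to $1$, $Sp(1)$, $SU(3)$ or $G_2$. The other isotropy groups are $Spin(5)$, $Spin(6)$ and $Spin(7)$.

\begin{lemma}\label{F4}
Every pair in $\m$ is fixed by a long root subgroup $Sp(1)\subset H$. Thus it is tangent to a fixed point set $T^1\HH P^2$.
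\end{lemma}
\begin{proof}
We may change the basis $p,v$ of the plane freely. Write $p=p_1+p_2$ and $v=v_1+v_2$ according to $\so(9)+\OO^2$. Let $x_1,x_2$ and $y_1,y_2$ be the $\R^7$-components of $p_1$ and $v_1$. Up to sign, the $\h$-component of $[p_1,v_1]$ is $x_1\wedge y_1+x_2\wedge y_2$.

If $p_2,v_2$ are dependent, assume $p_2=0$. Then $[p_1,v_1]=0$, so the four vectors span at most a plane, and $Spin(5)=Sp(2)$ fixes $p_1$ and $v_1$. The vector $v_2$ lies in $\ker p_1$, which is $0$ or the standard module $\HH^2$. So it is fixed by an $Sp(1)$.

Otherwise $p_2,v_2$ are tangent to a $\C P^2\subset\OO P^2$. Their bracket lies in the centralizer $\so(3)+\R J$ of $SU(3)$ in $\so(9)$, where $J$ has rank $6$, and its $\so(3)$-part is nonzero. It equals $-[p_1,v_1]$, which has rank at most $6$. So the $J$-part vanishes, and the plane of $p_2,v_2$ is totally real. We may assume that $p_2=(1,0)$ and $v_2=(0,1)$. Then $\R^9=\Pi_0+{\rm Im}\,\OO$, and $[p_1,v_1]$ spans $\so(\Pi_0)$.

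Now $x_1\wedge y_1+x_2\wedge y_2$ is decomposable, so the four vectors span at most three dimensions. Hence $p_1,v_1\in\so(\Pi_0+E)$ and $\Pi\subset\Pi_0+E$, for a $3$-plane $E\subset{\rm Im}\,\OO$. If $\R+E$ is a subalgebra, its pointwise stabilizer in $G_2$ is the required group.

If not, multiplication maps $\Lambda^2E$ injectively into $\OO/(\R+E)$. The equation $p_1v_2=v_1p_2$ then shows that the $\Lambda^2E$-components of $p_1$ and $v_1$ vanish, and that
$$p_1=\begin{pmatrix}x&y\\y&-x\end{pmatrix},\qquad v_1=\begin{pmatrix}y&-x\\-x&-y\end{pmatrix},\qquad x,y\in E.$$
Since $[p_1,v_1]\in\so(\Pi_0)$, we have $x\wedge y=0$. Thus $p_1,v_1\in\Pi_0\wedge e$ for some $e\in E$. They are nonzero and orthogonal to $\h$, so $\Pi$ meets $\Pi_0+\R e$. Therefore $E$ can be replaced by a plane, which generates a quaternion subalgebra.
\end{proof}

\medskip
So there are no pairs for $L=1$, and none with $v\perp\g^L$ for $L=Sp(1)$. The core of $Sp(1)$ is (c) with $n=2$.

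For $L=SU(3)$, $G_2$, $Spin(6)$ and $Spin(7)$, the long root subgroups in $L$ are conjugate. So the cores and the sets $Y$ are those of $T^1\HH P^2$ with $(k,\F)=(1,\C)$, $(1,\R)$, $(0,\C)$ and $(0,\R)$. For these we verified (A) and (B1).

For $L=Spin(5)$ the core is $(\so(4),\so(2))$. The component $\R^4\otimes\R^5$ has empty $Y$, because $x_1,x_2$ are independent. In $\OO^2$, the kernel $K_p$ is nonzero only when $p$ lies in an ideal of $\so(4)$. Then $K_p\cong E_p\cong\HH^2$, and (B2) holds.

\subsection{The spaces (f)}

The principal isotropy groups act trivially on $\g$, and their cores were treated above. A nonzero vector $p\in\m^H$ has $\z(p)\cap\m=\R p$. We check the remaining isotropy groups.

For $Sp(2)$, the effective weights on the root planes are $3,2,1,1$. The groups are $\Z_2$ and $\Z_3$, and their cores $\fu(2)$ have no flats. In both cases $\n$ is a sum of three equivalent planes and lies in $\m$. The kernel $K_p$ is nonzero on finitely many leaves, where it is one plane. So (B2) holds.

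For $G_2$, the only group is $\Z_3$, with core $(\su(3),\R\,\diag(i,i,-2i))$. Here $\n=\C^3$, and $\n\cap\h$ is the last coordinate line. So $Y$ is given by $P=0$. Modulo $N$ it has dimension $2$, in a leaf of dimension $4$, and (B1) holds.

For $SU(4)$, write $p=(t,x,y,w)\in\R z+\C^2+\C^2+\C$, with $z=\diag(i,i,-2i,0)$. The group acts by $(t,Ax,\eta Ay,\eta w)$, where $\eta=\zeta^4$. The remaining isotropy groups occur when exactly one of $x,y,w$ is nonzero. Their cores have no flats, and $K_p\ne0$ only on finitely many leaves.

If $w\neq0$, then $L=SU(2)$, and $\C^2+\C^2\subset\m$ consists of two equivalent modules. If $x\ne0$, then $L$ is a circle, and $\C^2+\C\subset\m$ consists of three. In both cases $K_p$ is at most one of them.

If $y\neq0$, assume $y\in\g_{e_2-e_4}$. The circle $L$ has weight two on $\g_{e_1-e_2}+\g_{e_1-e_4}$, where $K_p=0$. It has weight one on the three root planes containing the index $3$, and $K_p$ is at most one plane. So (B2) holds in all three cases.

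By Theorem \ref{exist}, every space in (a)--(f) admits an invariant Finsler metric of positive flag curvature. Together with Section 4, this proves Theorem \ref{main}.

\end{document}
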